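# Minimal Generating Sets for the Torelli Group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Johnson proved that the Torelli group of a closed surface of genus $g\ge 3$ needs at least $\binom{2g+1}{3}$ generators, and asked whether this many suffice. We show that they do for every $g\ge 3$. We also show that the group generated by all hyperelliptic involutions is generated by $\binom{2g+1}{3}+1$ of them and by no fewer.

## §1. Introduction

**1.1.** In this paper we determine the least number of generators of the Torelli group. Let $\Gamma_g$ be the mapping class group of a closed oriented surface $\Sigma_g$ of genus $g$. The Torelli group $\mathcal I_g$ consists of the classes acting trivially on $H_1(\Sigma_g;\mathbf Z)$. Let $\hat{\mathcal I}_g$ be the group of classes acting as $\pm1$.

We write $D_a$ for the positive Dehn twist on a simple closed curve $a$. A *bounding pair map* is a product $D_aD_b^{-1}$, where $a,b$ are disjoint, non-isotopic, non-separating curves whose union separates. It has *genus one* if $a\cup b$ bounds a 2-holed torus.

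**Theorem.** *Let $g\ge3$ and $N_g=\binom{2g+1}{3}$.*

*(a) The group $\mathcal I_g$ is generated by $N_g$ bounding pair maps of genus one.*

*(b) The Torelli groups of the genus $g$ surfaces with one marked point and with one boundary component are generated by $N_g+2g$ and by $N_g+2g+1$ bounding pair maps respectively.*

*(c) The group $\hat{\mathcal I}_g$ is generated by $N_g+1$ hyperelliptic involutions.*

*The groups in (a) and (b) have no smaller generating sets of any kind, and fewer hyperelliptic involutions do not generate $\hat{\mathcal I}_g$.*

The lower bounds come from Johnson's computation [Jo3] of the first homology with $\mathbf Z_2$ coefficients. Its dimension is $N_g$ for $\mathcal I_g$, and $N_g+2g+1$ for the surface with one boundary component.

In [Jo2] Johnson found a generating set of size exponential in $g$. He reduced it to $N_3=35$ elements in genus 3 and asked whether $N_g$ elements always suffice. The question is repeated in Margalit's problem list [Ma]. Putman [Pu3] gave the first cubic bound, with main term $57\binom g3$, and the work of Church and Putman [CP] lowers the constant to 42. The latter bound is asymptotic to $7g^3$, whereas $N_g$ is asymptotic to $\frac43g^3$. To our knowledge, the question was open for every $g\geq4$.

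**1.2.** In his paper [Lu] on torsion generators, Luo observed that if $f(a)=b$, then
$$D_aD_b^{-1}=(D_afD_a^{-1})\,f^{-1}.\tag{1}$$
Following Harer [Ha], he combined this with the lantern relation to force Dehn twists into a given subgroup. He also noted that, by (1), a bounding pair map is a product of two hyperelliptic involutions. His general scheme is to split the group along an exact sequence, generate the commutator subgroup, and let homology decide the rest.

We use (1) in §1.3 and for part (c). Our induction, which loosely resembles his scheme, works with the stabilizer of a curve in $\mathcal I_g$. Putman [Pu3] showed that two such stabilizers generate $\mathcal I_g$. Each is an extension of a Torelli group of genus $h=g-1$ by the commutator subgroup $[\pi,\pi]$ of a free group of rank $2h$ (see [Pu1]).

The new point is that $[\pi,\pi]$ is generated by the boundary loop and the Torelli orbits of $2h^2+h$ separating loops. We reduce this to an elementary statement about symplectic lattices. The resulting count loses nothing, because
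$$N_{h+1}=N_h+(2h+1)+2(2h^2+h).\tag{2}$$

**1.3.** The induction starts in genus 3, where part (a) is Johnson's. For part (c) we need all 35 generators to be inverted by one involution, so we include a short proof. It follows the plan of [Jo2], which is to show that the generators span a normal subgroup.

View $\Sigma_3$ as the double cover of the sphere branched at $\infty$ and at the consecutive vertices $p_1,\dots,p_7$ of a convex heptagon. Let $\iota$ be the covering involution. Call a circle $Y$ *balanced* if it has four branch points on each side. It lifts to two curves $y$ and $y'=\iota(y)$. Then $t_Y=D_yD_{y'}^{-1}$ is a bounding pair map of genus one, defined up to inversion.

For a 4-element subset $A$ of $\{p_1,\dots,p_7\}$, let $Y_A$ bound a small neighborhood of the convex hull of $A$. Let $J$ be generated by the 35 maps $t_{Y_A}$.

Let $e_i$ be the preimage of the side $p_ip_{i+1}$, for $1\le i\le6$. Let $b,b'$ be the lifts of $Y_B$, where $B=\{p_1,\dots,p_4\}$. The twists on $e_1,\dots,e_6,b$ are the Humphries generators of $\Gamma_3$. We show that they normalize $J$.

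Let $D=D_{e_i}$ and $t=t_{Y_A}$. If $A$ contains both or neither of $p_i,p_{i+1}$, then $D$ commutes with $t$. Otherwise one of the two half-twists on $p_ip_{i+1}$ carries $Y_A$ to some $Y_{A'}$. So one of $u=DtD^{-1}$ and $v=D^{-1}tD$ lies in $J$. Since $e_i$ meets $y$ and $y'$ once each, the braid relations give $v=tu^{-1}t$. Hence both lie in $J$, and $D$ normalizes $J$.

These half-twists generate a group which is transitive on balanced circles. Therefore $J$ contains every $t_Y$. It follows that $J$ is normalized by $\iota$, by $D_bD_{b'}$, and hence by $D_b^2=t_{Y_B}D_bD_{b'}$.

It remains to show, for $t=t_{Y_A}$ and $A\ne B$, that one of $D_btD_b^{-1}$ and $D_b^{-1}tD_b$ lies in $J$. After an isotopy, $Y_A$ and $Y_B$ meet twice and cut the sphere into four bigons.

Suppose $|A\cap B|$ is odd. Then two opposite bigons contain one branch point each, and the other two contain three each. So $y,y',b,b'$ form a $2\times2$ grid on a torus, with a handle attached in each of two diagonally opposite squares. The map $t$ drags one handle once around its row. Thus $t^{\varepsilon}(b)=b'$ for a suitable sign $\varepsilon$. By (1), $D_bt^\varepsilon D_b^{-1}=D_bD_{b'}^{-1}t^\varepsilon\in J$.

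Suppose $|A\cap B|=2$. Then a neighborhood of $Y_A\cup Y_B$ lifts to two disjoint 4-holed spheres with isotopic boundaries. Label the curves so that $b$ and $y$ lie in the same one. The lantern relation and its conjugate by $\iota$ read
$$D_bD_yD_z=\Delta=D_{b'}D_{y'}D_{z'}.$$
Here $\Delta$ is the product of the four boundary twists, and $z,z'$ lie over a balanced circle. Hence $J$ contains
$$(D_bD_{b'}^{-1})(D_yD_{y'}^{-1})(D_zD_{z'}^{-1})=D_{b'}^{-1}D_{y'}^{-1}D_{b'}D_{y'}.$$
Conjugating by $\iota$ gives $k=D_b^{-1}D_y^{-1}D_bD_y\in J$. So $D_b^{-1}t^{-1}D_b=kt^{-1}\in J$.

Thus $J$ is normal in $\Gamma_3$. For $g\geq3$, the conjugates of a genus one bounding pair map generate $\mathcal I_g$ [Jo1]. So $J=\mathcal I_3$. By (1), the group $\hat{\mathcal I}_3$ is generated by $\iota$ and the 35 involutions $D_y\iota D_y^{-1}$.

**1.4.** The theorem says that $\mathcal I_g$ needs no more generators than its abelianization. We do not know whether the same is true of the Johnson kernel.

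**1.5.** Section 2 fixes notation and recalls known facts. Section 3 proves the statement about lattices, and section 4 applies it to the commutator subgroup. Section 5 carries out the induction.

## §2. Pushing Maps and Stabilizers

We use freely the change of coordinates principle, the lantern relation, the Birman exact sequences and the surjectivity of the symplectic representation. All can be found in [FM].

**2.1.** Let $S$ be a surface of genus $h\ge3$ with one boundary component. Let $\Gamma(S)$ be its mapping class group, with the boundary fixed pointwise. Let $\mathcal I(S)$ be the subgroup acting trivially on $H=H_1(S;\mathbf Z)$, and let $D_\partial$ be the boundary twist.

We base $\pi=\pi_1(S)$ at a point of $\partial S$. Choose standard free generators $x_1,y_1,\dots,x_h,y_h$, and put $c_i=x_iy_ix_i^{-1}y_i^{-1}$. The boundary loop is $\partial=c_1\cdots c_h$.

A *simple loop* in $S$ is an element of $\pi$ represented by an embedded loop. Every subword of $\partial$ is a simple loop, since it is a side or a diagonal of the usual polygon for $S$. The non-trivial separating simple loops are the elements $f(c_1\cdots c_j)^{\pm1}$ with $f\in\Gamma(S)$.

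**2.2.** Let $\bar S$ be the closed surface obtained by collapsing $\partial S$ to a point $*$. Let $P\subset\mathcal I(S)$ be the kernel of $\Gamma(S)\to\Gamma_h$. Then $D_\partial$ is central and $P/\langle D_\partial\rangle\cong\pi_1(\bar S,*)$.

Let $z$ be a non-separating embedded loop in $\bar S$ through $*$, and let $z_1,z_2$ bound a neighborhood of it. The bounding pair map $p_z=D_{z_1}D_{z_2}^{-1}$ lies in $P$ and projects to $z^{\pm1}$. We call it and its inverse the *pushes* along $z$.

Write $\bar S$ as a regular $4h$-gon with opposite sides identified and with vertex $*$. The sides give $2h$ loops which generate $\pi_1(\bar S,*)$. Any two of them meet only at $*$, and cross there. We call such a system a *star*. The half-turn of the polygon is a hyperelliptic involution which reverses each loop of the star. Every non-separating embedded loop through $*$ belongs to a star, and every hyperelliptic involution fixing $*$ reverses the loops of some star.

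**Lemma.** *The twist $D_\partial$ is a product of three pushes, and $P$ is generated by $2h+1$ pushes.*

**Proof.** The loops $y_1$ and $x_2$ have algebraic intersection number zero. So a neighborhood of their union in $\bar S$ is a 3-holed sphere containing $*$, and its boundary curves are non-separating. Apply the lantern relation to the corresponding 4-holed sphere in $S$. It writes $D_\partial$ as a product of three pushes, two of which are along $y_1$ and $x_2$. The third push and the pushes along all the $x_i,y_i$ therefore generate $P$. $\square$

**2.3. Lemma.** *Suppose an embedded arc or closed curve $x$ meets each of two disjoint curves $a,b$ transversely in one point. Then $D_aD_b^{-1}(x)$ can be made disjoint from $x$, except at the end points.*

**Proof.** The two twists turn in opposite directions. Start along the side of $x$ towards which the first twist turns. After going around the first curve we arrive on the other side of $x$. From there we go around the second curve and return to the original side. At no time do we cross $x$. $\square$

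**2.4.** We need the following connectivity theorem.

**Theorem.** ([Pu2]; see also [HM]) *On a closed surface of genus at least 3, any two homologous oriented non-separating curves are joined by a sequence of curves in the same homology class, in which consecutive curves are disjoint.*

Write $\mathcal I_\alpha$ for the stabilizer in $\mathcal I_g$ of the isotopy class of a curve $\alpha$.

**Corollary.** ([Pu3]) *If $g\ge3$ and the curves $\alpha,\beta\subset\Sigma_g$ meet in one point, then $\mathcal I_\alpha$ and $\mathcal I_\beta$ generate $\mathcal I_g$.*

**Proof.** Orient $\alpha$ and $\beta$. The group $\mathcal I_g$ is transitive on the curves homologous to $\alpha$. It is also transitive on the pairs of curves which meet once and are homologous to $\alpha,\beta$. By the theorem, it is generated by $\mathcal I_\alpha$ and the elements $f$ for which $\alpha_1=f(\alpha)$ is disjoint from $\alpha$.

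Given such an $f$, take a curve meeting $\alpha$ and $\alpha_1$ once each. It consists of one arc in each piece of $\Sigma_g-(\alpha\cup\alpha_1)$. By dragging a boundary component around each piece and twisting on $\alpha$, we can change its class by any element of $[\alpha]^\perp$. So there is such a curve $\beta_1$ homologous to $\beta$.

Choose $f_1\in\mathcal I_\alpha$ with $f_1(\beta)=\beta_1$. Then choose $f_2\in\mathcal I_\beta$ with $f_2(\alpha)=f_1^{-1}(\alpha_1)$. We get $f\in f_1f_2\,\mathcal I_\alpha$. $\square$

## §3. Summands of a Symplectic Lattice

**3.1.** In this section $H$ is a lattice of rank $2h\ge6$ with a unimodular alternating form $x\cdot y$. A *summand* is a subgroup $W$ with $H=W\oplus W^\perp$. A *plane* is a summand of rank 2.

A family $\mathcal G$ of summands is *closed* if it has the following property. Whenever $W_1,W_2$ are orthogonal summands and two of $W_1$, $W_2$, $W_1\oplus W_2$ belong to $\mathcal G$, so does the third.

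For $x\cdot y=0$, define the symplectic map
$$E_{x,y}(v)=v+(x\cdot v)y+(y\cdot v)x.$$
It fixes $x$ and $y$. Also $E_{x,y}=E_{y,x}$, and $E_{mx,y}=E_{x,my}$ for integers $m$.

Fix a closed family $\mathcal G$ and a symplectic basis $a_1,b_1,\dots,a_h,b_h$ with $a_i\cdot b_i=1$. Let $U_i=\langle a_i,b_i\rangle$. Assume:

(S0) $U_1,\dots,U_h\in\mathcal G$.

For $x\in U_i$, put
$$Y(x)=\{y\in U_i^\perp : E_{x,y}(U_i)\in\mathcal G\}.$$
This set contains $0$. For $x\in U_i$ and $y\in U_j$ with $i\neq j$, write $x\sim y$ if $y\in Y(x)$. This relation is symmetric, because $E_{x,y}(U_i)\oplus E_{x,y}(U_j)=U_i\oplus U_j\in\mathcal G$. Consider three more conditions.

(S1) $x\sim y$ whenever $x\in\{a_i,b_i\}$, $y\in\{a_j,b_j\}$ and $i<j$.

(S2) For each $i$ and each $x\in\{a_i,b_i\}$, there is $j\ne i$ with $x\sim a_j+b_j$.

(S3) There are $i\ne j$ with $a_i+b_i\sim a_j+b_j$.

Once the indices in (S2) and (S3) are chosen, the four conditions say that $\mathcal G$ contains
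$$h+4\tbinom h2+2h+1=2h^2+h+1$$
specified planes.

**Proposition.** *A closed family which satisfies (S0)–(S3) for some symplectic basis contains every plane.*

The proof occupies the rest of the section.

**3.2. Lemma.** *Assume (S0), and let $x\in U_i$.*

*(a) Let $W_1,W_2\in\mathcal G$ be orthogonal and contained in $U_i^\perp$. Let $w_1\in W_1$ and $w_2\in W_2$. If two of $w_1$, $w_2$, $w_1+w_2$ lie in $Y(x)$, so does the third.*

*(b) Let $i,j,k$ be distinct. Let $y,u\in U_j$ and $z,w\in U_k$, with $y\sim z$. Suppose that $u$, $w$, $(y\cdot u)z$ and $(z\cdot w)y$ lie in $Y(x)$. Then*
$$u+(z\cdot w)y\in Y(x)\iff w+(y\cdot u)z\in Y(x).$$

**Proof.** Suppose $W\in\mathcal G$ lies in $U_i^\perp$, and let $w\in W$. Then $E_{x,w}$ preserves $U_i\oplus W\in\mathcal G$. So $w\in Y(x)$ if and only if $E_{x,w}(W)\in\mathcal G$. Part (a) now follows from the orthogonal decomposition
$$E_{x,w_1+w_2}(W_1\oplus W_2)=E_{x,w_1}(W_1)\oplus E_{x,w_2}(W_2).$$

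For (b), put $E=E_{y,z}$. By (a) for the planes $U_j,U_k$, both $Eu=u+(y\cdot u)z$ and $Ew=w+(z\cdot w)y$ lie in $Y(x)$. The planes $E(U_j),E(U_k)$ belong to $\mathcal G$, since $y\sim z$. By (a) for these planes, $Y(x)$ contains
$$Eu+Ew=\big(u+(z\cdot w)y\big)+\big(w+(y\cdot u)z\big).$$
The two terms on the right lie in $U_j$ and $U_k$. A last use of (a) finishes the proof. $\square$

**3.3.** Call a symplectic basis *saturated* if $\mathcal G$ contains every plane which contains a primitive vector of some $U_i$.

**Lemma.** *A basis which satisfies (S0)–(S3) is saturated.*

**Proof.** *Step 1. If $x\in\{a_i,b_i\}$ and $y\in\{a_j,b_j\}$ with $i\ne j$, then $x\sim my$ for every integer $m$.*

Choose a third index $k$. By (S1) and lemma 3.2(a), $Y(x)$ contains $b_k$ and $b_k+y$. The planes $E_{y,a_k}(U_j)$ and $E_{y,a_k}(U_k)$ belong to $\mathcal G$. They contain $my$ and $b_k+y$ respectively. Applying lemma 3.2(a) to them, and then to $U_j,U_k$, gives
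$$my\in Y(x)\iff(m+1)y+b_k\in Y(x)\iff(m+1)y\in Y(x).$$
Since $0\in Y(x)$, the claim follows.

*Step 2. Let $x\in U_i$. Suppose $Y(x)$ contains all multiples of $a_l$ and $b_l$ for every $l\ne i$. Suppose it also contains $a_j+b_j$ for some $j\neq i$. Then $Y(x)=U_i^\perp$.*

Let $k\ne i,j$, and let $m,n$ be integers. Apply lemma 3.2(b) with
$$y=ma_j,\qquad z=a_k,\qquad u=b_j+\varepsilon a_j,\qquad w=nb_k,$$
where $\varepsilon$ is $0$ or $1$. Here $y\sim z$ by step 1. For both values of $\varepsilon$ we obtain
$$b_j+(\varepsilon+mn)a_j\in Y(x)\iff ma_k+nb_k\in Y(x).\tag{3}$$
Take $n=1$ and compare the two values of $\varepsilon$. We see that $b_j+ma_j$ lies in $Y(x)$ if and only if $b_j+(m+1)a_j$ does. So all these vectors lie in $Y(x)$, and (3) gives $U_k\subset Y(x)$.

In particular $a_k+b_k\in Y(x)$. Exchanging $j$ and $k$ then gives $U_j\subset Y(x)$. Lemma 3.2(a) now shows that $Y(x)=U_i^\perp$.

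*Step 3.* By step 1 and (S2), step 2 applies to every basis vector. Now let $x\in U_i$ be arbitrary, and let $y$ be a basis vector outside $U_i$. Then $y\sim mx$, which means $x\sim my$. So every $x$ satisfies the first hypothesis of step 2.

It follows that step 2 applies to the two vectors in (S3). At least one of them lies outside $U_i$, and that one is related to $x$. So $x$ satisfies the second hypothesis too. Hence $Y(x)=U_i^\perp$ for all $x\in U_i$.

Finally, let $x\in U_i$ be primitive, and choose $x'\in U_i$ with $x\cdot x'=1$. Every plane containing $x$ has the form $\langle x,x'+y\rangle=E_{x,y}(U_i)$ with $y\in U_i^\perp$. So it belongs to $\mathcal G$. $\square$

**3.4.** We now prove proposition 3.1. Start with any saturated basis and apply $E_{a_1,a_2}$ to it. Only two vectors change. They become
$$b_1'=b_1+a_2,\qquad b_2'=b_2+a_1.$$
We check (S0)–(S3) for the new basis.

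The $i$-th new plane contains $a_i$, so (S0) holds. For the new basis, $x\sim y$ holds as soon as $x$ or $y$ is a primitive vector of an old plane, because $E_{x,y}$ fixes $x$ and $y$. The plane $U_3$ is unchanged, so this gives (S2) and (S3). It also gives all of (S1) except $b_1'\sim b_2'$. For that relation, note that
$$E_{b_1',b_2'}(a_1)=a_1-b_2'=-b_2.$$
So the plane in question contains $b_2$ and belongs to $\mathcal G$. By lemma 3.3, the new basis is saturated.

Saturation is also preserved by permuting the $U_i$ and by changing the symplectic basis within one $U_i$. These operations and $E_{a_1,a_2}$ generate $Sp(2h,\mathbf Z)$. Moreover $E_{a_1,a_2}^{-1}$ is conjugate to $E_{a_1,a_2}$ by a change of sign on $U_1$. Hence every symplectic basis is saturated, and $\mathcal G$ contains every plane. $\square$

## §4. The Commutator Subgroup of the Surface Group

We return to the notation of §2.1, and let $U_i=\langle[x_i],[y_i]\rangle\subset H$. Let $C\subset[\pi,\pi]$ be the subgroup generated by the separating simple loops. It is invariant under $\Gamma(S)$.

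**4.1.** Let $W\subset H$ be a summand of rank $2j$. A *loop of type $W$* is an element $f(c_1\cdots c_j)$, where $f\in\Gamma(S)$ carries $U_1\oplus\dots\oplus U_j$ to $W$.

**Lemma.** *Let $K\subset\pi$ be a subgroup invariant under $\mathcal I(S)$. Let $\mathcal G(K)$ be the family of summands $W$ such that $K$ contains a loop of type $W$. Then $\mathcal G(K)$ is closed. If it contains every plane, then $K\supset C$.*

**Proof.** Suppose $f$ and $f'$ define loops of the same type. Then $f^{-1}f'$ preserves $U_1\oplus\dots\oplus U_j$ and its orthogonal complement. So it acts on $H$ like some mapping class $k$ which fixes $c_1\cdots c_j$. The element $f'k^{-1}f^{-1}$ lies in $\mathcal I(S)$ and carries the first loop to the second. Thus $K$ contains either all loops of a given type or none.

The identity $c_1\cdots c_j=(c_1\cdots c_i)(c_{i+1}\cdots c_j)$ shows that, for orthogonal $W_1,W_2$, some loop of type $W_1\oplus W_2$ is a product of loops of types $W_1$ and $W_2$. Both assertions follow. $\square$

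**4.2.** We must show that $C=[\pi,\pi]$. For an interior base point this is well known (see [Pu1]), and the set of separating simple loops is then invariant under conjugation. With the base point on the boundary, normality has to be proved.

**Lemma.** *If $x,x'\in\pi$ are homologous non-separating simple loops, then $x'\in xC$ and $x'\in Cx$.*

**Proof.** It suffices to prove the first statement, since the second is the first for the inverse loops. Let $\bar x$ be the image of $x$ in $\bar S$, and put
$$L=\{f\in\Gamma(S): f(x)\in xC\}.$$
This is a subgroup, because $C$ is invariant. It contains the twist on every curve disjoint from $x$, and so it contains $p_{\bar x}$. We first show that $P\subset L$.

Let $z$ be an embedded loop which meets $\bar x$ only at $*$ and crosses it there. Then $x$ meets $z_1$ and $z_2$ once each. By lemma 2.3, $x^{-1}p_z(x)$ is a simple loop. It is null-homologous, hence separating. So $p_z\in L$. Since $\bar x$ belongs to a star, $L\cap P$ maps onto $\pi_1(\bar S,*)$. It remains to show that $D_\partial\in L$.

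Let $e$ be a curve disjoint from $x$ such that $\bar S-(\bar x\cup e)$ is connected. Let $e'$ be the band sum of $e$ and $\partial S$ along an arc disjoint from $x$. Extend this arc across $e$ to an embedded loop $z$ which meets $e$ once and returns to $*$ from the other side of $\bar x$, without meeting $\bar x$ elsewhere. One of the two pushes along $z$ carries $e$ to $e'$. Since $p_z$ and $D_e$ lie in $L$, so does $D_{e'}$.

As $h\ge3$, there is a 3-holed sphere $Q$ in $\bar S-\bar x$ with connected complement in $\bar S-\bar x$. Let $e_1,e_2,e_3$ be its boundary curves. Join $\partial S$ to $e_3$ by an arc outside $Q\cup x$. A neighborhood of the union of $Q$, the arc and $\partial S$ is a 4-holed sphere bounded by $\partial S,e_1,e_2,e_3'$. Prolong the arc inside $Q$ to define $e_1'$ and $e_2'$. For a suitable numbering of $e_1,e_2$, the lantern relation is
$$D_\partial D_{e_1}D_{e_2}D_{e_3'}=D_{e_3}D_{e_1'}D_{e_2'}.$$
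Six of these twists lie in $L$. Hence $D_\partial\in L$, and $P\subset L$.

Now suppose that $\bar x$ and $\bar x'$ are freely isotopic as oriented curves. Then some homeomorphism of $(\bar S,*)$, isotopic to the identity of $\bar S$, carries one to the other. So $x'=\partial^if(x)\partial^j$ for some $f\in P$ and integers $i,j$. Conjugation by $\partial$ is induced by $D_\partial^{\pm1}$, so we may take $i=0$. Since $\partial\in C$, we get $x'\in xC$. Thus the coset $xC$ depends only on the free isotopy class of the oriented curve $\bar x$.

Next consider two disjoint, non-isotopic, homologous non-separating curves in $\bar S$. By change of coordinates they are represented by the simple loops $f(y_1^{-1})$ and $f(y_1^{-1}c_2\cdots c_j)$, for some $f\in\Gamma(S)$ and some $2\le j\le h-1$. These loops define the same coset. Theorem 2.4 completes the proof. $\square$

**4.3. Proposition.** *$C=[\pi,\pi]$.*

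**Proof.** We first check that
$$x_0c_2x_0^{-1}\in C\quad\text{for}\quad x_0=y_1^{-1},\ \ x_2,\ \ y_1^{-1}x_2.\tag{4}$$
These three loops are simple, and so is $y_1^{-1}c_2$. Lemma 4.2 for the pair $y_1^{-1}$, $y_1^{-1}c_2$ gives the first case.

In the other two cases write $x_0=wx_2$, with $w=1$ or $w=y_1^{-1}$. Let $T$ be the twist which conjugates $x_2,y_2$ by $c_2$ and fixes the other generators. By lemma 4.2, $C$ contains
$$T(x_0)x_0^{-1}=(wc_2w^{-1})(x_0c_2^{-1}x_0^{-1}).$$
The first factor lies in $C$. This proves (4).

Now let $x$ be any non-separating simple loop, and put $v=[x]$ and $K=x^{-1}Cx$. By lemma 4.2, $K$ depends only on $v$. So it is invariant under $\mathcal I(S)$.

Let $U$ be a plane such that each of the components of $v$ in $U$ and $U^\perp$ is primitive or zero. Then some $f\in\Gamma(S)$ carries $(U_2,[x_0])$ to $(U,v)$, for one of the loops $x_0$ in (4). By (4), $f(c_2)\in f(x_0)^{-1}Cf(x_0)=K$. So $U\in\mathcal G(K)$.

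Choose a symplectic basis with $a_1=v$. We verify (S0)–(S3) for $\mathcal G(K)$ and this basis. Condition (S0) follows from the last paragraph. By the symmetry of $\sim$, each remaining condition concerns a plane $E_{s,t}\langle a_i,b_i\rangle$ with $i\ne1$, where $s\in\{a_i,b_i,a_i+b_i\}$ and $t\in\{a_j,b_j,a_j+b_j\}$ for some $j\neq i$. We have
$$E_{s,t}^{-1}(v)=v-(t\cdot v)s,\qquad t\cdot v\in\{0,-1\}.$$
So the components of $v$ in this plane and in its complement are primitive or zero, and the plane belongs to $\mathcal G(K)$.

By proposition 3.1 and lemma 4.1, $K\supset C$. Thus $xCx^{-1}\subset C$ for every non-separating simple loop $x$. These loops include the generators of $\pi$ and their inverses, so $C$ is normal.

By lemma 4.2, $\mathcal I(S)$ acts trivially on $\pi/C$. On the other hand, $\pi/C$ is a quotient of $\pi_1(\bar S,*)$, on which $P$ induces all inner automorphisms. Therefore $\pi/C$ is abelian. $\square$

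**4.4. Corollary.** *There are $2h^2+h$ simple loops, each bounding a 1-holed torus, with the following property. Every $\mathcal I(S)$-invariant subgroup of $\pi$ which contains these loops and $\partial$ contains $[\pi,\pi]$.*

**Proof.** Take one loop of type $U$ for each of the $2h^2+h+1$ planes $U$ specified in §3.1, except $U_h$. Let $K$ be a subgroup as in the statement. Since $\partial$ has type $H$, the closed family $\mathcal G(K)$ contains $U_h$ as well. Now apply proposition 3.1, lemma 4.1 and proposition 4.3. $\square$

## §5. The Generators of the Torelli Group

**5.1.** Let $g=h+1\ge4$, and let $\alpha,\beta\subset\Sigma_g$ meet in one point. Identify $S$ with the complement of a regular neighborhood of $\alpha\cup\beta$. Then $\mathcal I(S)=\mathcal I_\alpha\cap\mathcal I_\beta$.

**Proposition.** *The group $\mathcal I_\alpha$ is generated by $\mathcal I(S)$ and $2h^2+h$ bounding pair maps $D_\alpha D_{\alpha'}^{-1}$ of genus one, where each $\alpha'$ meets $\beta$ once.*

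**Proof.** Cut $\Sigma_g$ along $\alpha$, and collapse the two boundary circles to marked points $p$ and $q$. The result $F$ is the union of $S$ and a disk containing $p$ and $q$. The curve $\beta$ becomes an arc from $p$ to $q$ in this disk.

Cutting gives a homomorphism from the stabilizer of the oriented curve $\alpha$ to the pure mapping class group $\Gamma(F,p,q)$. Its kernel is $\langle D_\alpha\rangle$. So it is injective on $\mathcal I_\alpha$, and we regard $\mathcal I_\alpha$ as a subgroup of $\Gamma(F,p,q)$. Forgetting $p$ gives the exact sequence
$$1\to\pi_1(F-q,p)\to\Gamma(F,p,q)\to\Gamma(F,q)\to1.$$
Join $p$ to the base point of $S$ by an arc in the disk which meets $\beta$ only at $p$. This identifies the kernel with $\pi$. Conjugation by $\mathcal I(S)$ becomes the usual action on $\pi$.

The image of $\mathcal I_\alpha$ in $\Gamma(F,q)$ lies in the Torelli group, and $\mathcal I(S)$ already maps onto that group. So $\mathcal I_\alpha$ is generated by $\mathcal I(S)$ and $\mathcal I_\alpha\cap\pi$. Dragging $p$ along a loop $w$ changes the class of the arc $\beta$ in $H_1(F,\{p,q\})$ by $\pm[w]$. Hence $\mathcal I_\alpha\cap\pi\subset[\pi,\pi]$.

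Let $c$ be one of the loops of corollary 4.4, based at $p$. A neighborhood of $c$ has two boundary curves. One is a curve $d$ bounding a 1-holed torus in $S$. The other is a curve $\alpha'$ which meets $\beta$ once and bounds a 1-holed torus containing $p$ but not $q$. Dragging $p$ along $c$ gives $(D_dD_{\alpha'}^{-1})^{\pm1}$, and $D_d\in\mathcal I(S)$. In $\Sigma_g$ the curves $\alpha,\alpha'$ bound a 2-holed torus. So $t_c=D_\alpha D_{\alpha'}^{-1}$ is a bounding pair map of genus one, and its image in $\Gamma(F,p,q)$ is $D_{\alpha'}^{-1}$.

Let $M$ be generated by $\mathcal I(S)$ and the maps $t_c$. Then $M\cap\pi$ is invariant under $\mathcal I(S)$ and contains every $c$. It also contains $\partial$, because dragging $p$ around $q$ gives $D_\partial^{\pm1}$. By corollary 4.4, $M\supset[\pi,\pi]$. Hence $M=\mathcal I_\alpha$. $\square$

**5.2.** We prove parts (a) and (b) of the theorem by induction, starting from §1.3.

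Suppose $\mathcal I_h$ is generated by $N_h$ bounding pair maps of genus one. Lift each to $S$ by removing a disk outside its 2-holed torus. By lemma 2.2, these lifts and $2h+1$ pushes generate $\mathcal I(S)$. For a marked point, $2h$ pushes suffice. This gives (b) in genus $h$.

In $\Sigma_{h+1}$ the lifts are still bounding pair maps of genus one. So are the pushes, because $z_1\cup z_2$ now bounds a 2-holed torus containing $\alpha\cup\beta$.

Apply proposition 5.1 to $\alpha$ and to $\beta$. By corollary 2.4, $\mathcal I_{h+1}$ is generated by
$$N_h+(2h+1)+2(2h^2+h)$$
bounding pair maps of genus one. By (2), this number is $N_{h+1}$.

The lower bounds for the closed and the bounded surface were quoted in §1.1. The Torelli group of the bounded surface is an extension of that of the marked surface by a cyclic group. So the latter needs at least $N_g+2g$ generators.

**5.3.** We prove part (c). If hyperelliptic involutions $\iota_0,\dots,\iota_r$ generate $\hat{\mathcal I}_g$, then the $r$ products $\iota_0\iota_k$ generate $\mathcal I_g$. So $r\ge N_g$.

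For the upper bound we again use induction from §1.3. Suppose $\hat{\mathcal I}_h$ is generated by $N_h+1$ hyperelliptic involutions, and let $g=h+1$. Let $G\subset\hat{\mathcal I}_g$ be the subgroup preserving the unoriented curves $\alpha$ and $\beta$. It contains $\mathcal I(S)$. Collapsing the complement of $S$ gives a homomorphism from $G$ to the group $\hat{\mathcal I}(\bar S,*)$ of mapping classes of $(\bar S,*)$ acting as $\pm1$ on $H$. Its kernel is the central subgroup $\langle D_\partial\rangle$.

Every hyperelliptic involution of $\bar S$ fixing $*$ lifts to a hyperelliptic involution in $G$, by equivariant connected sum with the involution $-1$ of a torus. If it reverses a loop $z$, the lift exchanges $z_1$ and $z_2$. So by (1) and §2.2, every push is a product of two hyperelliptic involutions in $G$.

Represent the given generators of $\hat{\mathcal I}_h$ by involutions fixing $*$, and lift them to $G$. Let $\iota$ be one of the lifts, and take a star reversed by the corresponding involution. Add the $2h$ involutions $D_{z_1}\iota D_{z_1}^{-1}$, for $z$ in the star.

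By (1), the resulting subgroup $M$ contains the pushes along the star. So it maps onto $\hat{\mathcal I}(\bar S,*)$. Thus $M$ is normal in $G$, and $G/M$ is cyclic, generated by $D_\partial$. By lemma 2.2, $D_\partial$ is a product of six hyperelliptic involutions in $G$. Hence $G/M$ has order at most 2, and one of these six generates it. We conclude that $G$ is generated by $N_h+1+(2h+1)$ hyperelliptic involutions.

By corollary 2.4 and proposition 5.1, $\hat{\mathcal I}_g$ is generated by $G$ and $2(2h^2+h)$ further maps. We replace each by one involution. By symmetry, consider $t=D_\alpha D_{\alpha'}^{-1}$. We may assume $t\notin G$.

By lemma 2.3, the curve $\beta'=t(\beta)$ is disjoint from $\beta$. It is homologous but not isotopic to $\beta$, and it meets $\alpha$ once. Such a triple $(\alpha,\beta,\beta')$ is determined up to homeomorphism by the genera of the two sides of $\beta\cup\beta'$. Each type occurs in a branched double cover of the sphere. Indeed, take $\beta\cup\beta'$ over a circle enclosing an even number of branch points. Then take $\alpha$ over an arc which joins two branch points and crosses the circle once.

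So there is a hyperelliptic involution $j$ with $j(\alpha)=\alpha$ and $j(\beta)=\beta'$. Then $t^{-1}j\in G$, and $\langle G,t\rangle=\langle G,j\rangle$. By (2), the total number of involutions is $N_g+1$. $\square$

**5.4. Remarks.**

1. The induction adds $(2g-1)^2$ generators in passing from genus $g-1$ to genus $g$. This matches the identity $N_g=1^2+3^2+\dots+(2g-1)^2$.

2. The arguments of §3 and §4 need three handles in $S$. This is why genus 3 is treated separately in §1.3.
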